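\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\PP}{\mathscr P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}

\title{\textbf{Renewal theorem, spectral gaps and Fourier decay\\ for random walks on real reductive groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the renewal theorem with an exponential error term for all strongly irreducible products of random matrices which have an exponential moment, a positive exponent and an unbounded projective image. The main step is a spectral gap for random walks on an arbitrary real reductive group, uniform over the principal series. It also gives polynomial Fourier decay of the Furstenberg measure for all smooth phases of finite type. This removes the splitness assumption from the theorems of J.~Li. No sum-product estimate is used.
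\end{abstract}

\section{Introduction}

Let $V$ be a normed real vector space of finite dimension at least $2$, and write $\|g\|_V$ for the operator norm. Let $\mu$ be a Borel probability measure on $\mathrm{GL}(V)$ and $\Gamma_\mu$ the semigroup generated by its support. Throughout, $\mu$ has a finite exponential moment: $\max(\|g\|_V,\|g^{-1}\|_V)^\epsilon$ is integrable for some $\epsilon>0$. One calls $\mu$ \emph{strongly irreducible} if $\Gamma_\mu$ preserves no finite union of proper nonzero subspaces, and \emph{proximal} if some element of $\Gamma_\mu$ has a simple eigenvalue of strictly largest modulus. Let $g_1,g_2,\dots$ be independent with law $\mu$, let $S_n=g_n\cdots g_1$, and let $\lambda=\lim\frac1n\log\|S_n\|_V$ be the Lyapunov exponent.

Li \cite{Li} proved an exponential renewal theorem, a uniform spectral gap and polynomial Fourier decay when the Zariski closure of $\Gamma_\mu$ is connected, semisimple and split over $\R$. This leaves out $\mathrm{SL}_d(\mathbb C)$, $\mathrm{SO}(d,1)$ for $d\ge3$, and every other non-split group. Here we treat all groups.

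\subsection*{Renewal theorem}

The renewal theorem for random matrices is due to Kesten \cite{Ke} and Guivarc'h--Le Page \cite{GL}. For strongly irreducible proximal measures Boyer \cite{Bo} obtained a polynomial error term. As far as we know, this was the best rate outside the split case.

If $\mu$ is proximal, we call every norm on $V$ \emph{good}. Otherwise a good norm is a Euclidean norm for which the Zariski closure of $\Gamma_\mu$ is stable under transposition, as in \cite{Li}. A strongly irreducible measure always has a good norm \cite{Mo}.

\begin{thm}\label{thm:ren}
Suppose that $\mu$ is strongly irreducible, that the image of $\Gamma_\mu$ in $\mathrm{PGL}(V)$ is not relatively compact, that $\lambda>0$ and that the norm is good. There is $\epsilon>0$ such that, uniformly in $t\ge0$, $h\in[0,1]$ and unit vectors $v$,
\[
\sum_{n\ge0}\Prob\big(\log\|S_nv\|\in[t,t+h]\big)=\frac h\lambda+O(e^{-\epsilon t}).
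\]
The same holds with $\|S_n\|_V$ in place of $\|S_nv\|$.
\end{thm}

Integration by parts gives the version with test functions stated in \cite{Li}. The first two hypotheses are those of the recent local limit theorem of Grama, Quint and Xiao \cite{GQX}. Unboundedness cannot be dropped (Section \ref{sec:ex}).

\subsection*{Spectral gap}

For $x=\R v\in\mathbb PV$ put $\sigma_V(g,x)=\log(\|gv\|/\|v\|)$ and $P_zf(x)=\int e^{z\sigma_V(g,x)}f(gx)\,d\mu(g)$.

\begin{thm}\label{thm:proj}
Let $\mu$ be strongly irreducible and proximal. For every small $\gamma>0$ and every $t_0>0$ there are $C,a_0>0$ and $\rho<1$ such that, for $|a|\le a_0$, $|b|\ge t_0$ and $n\ge0$,
\[
\|P_{a+ib}^n\|_{C^\gamma(\mathbb PV)}\le C(1+|b|)^{2\gamma}\rho^n .
\]
\end{thm}

This is false without proximality (Section \ref{sec:ex}). The statement which holds in general lives on the flag variety. Let $\mathbf G$ be a connected reductive $\R$-group and $G=\mathbf G(\R)=KAN$ an Iwasawa decomposition. Let $M$ be the centralizer of $A$ in $K$, let $L=MA$, and let $\PP=G/LN$ be the flag variety, which we assume is not a point. Define $g\cdot k\in K$ and $\sigma(g,k)\in\fa$ by $gk\in(g\cdot k)e^{\sigma(g,k)}N$.

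An irreducible unitary representation of $L$ has the form $\tau=\pi\otimes e^{-i\vartheta}$, with $(\pi,E)$ an irreducible representation of $M$ and $\vartheta\in\fa^*$. Let $C^\gamma(K,\pi)$ be the space of $\gamma$-H\"older maps $f:K\to E$ with $f(k\ell)=\pi(\ell)^{-1}f(k)$ for $\ell\in M$. Given a measure $\mu$ on $G$, a Borel function $\omega:G\to\mathbb C$ with $|\omega|\le1$, and $z\in\fa^*_{\mathbb C}$, set
\[
P_zf(k)=\int_Ge^{z\sigma(g,k)}f(g\cdot k)\,\omega(g)\,d\mu(g).
\]
The main case is $\omega=1$. The weight will serve to handle disconnected groups. For a simple restricted root $\alpha$, let $\fl_\alpha=[\fg^\alpha,\fg^{-\alpha}]\subset\fl$. The frequency of $\tau$ is
\[
T(\tau)=\max_\alpha T_\alpha,\qquad T_\alpha=\sup\{\|d\tau(Z)\|:Z\in\fl_\alpha,\ \|Z\|\le1\}.
\]

\begin{thm}[Spectral gap]\label{thm:gap}
Let $\mu$ be a Zariski dense probability measure on $G$ with a finite exponential moment. For every small $\gamma>0$ and every $t_0>0$ there are $C,a_0>0$ and $\rho<1$ such that, for all $\tau=\pi\otimes e^{-i\vartheta}$ with $T(\tau)\ge t_0$, all $\varpi\in\fa^*$ with $\|\varpi\|\le a_0$, all $\omega$ and all $n\ge0$,
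\[
\|P^n_{\varpi+i\vartheta}\|_{C^\gamma(K,\pi)}\le C(1+\|d\tau\|)^{2\gamma}\rho^n .
\]
\end{thm}

If $G$ is semisimple and $\pi$ is trivial, then $T(\tau)\asymp\|\vartheta\|$, and we obtain Li's spectral gap on $C^\gamma(\PP)$ for every semisimple group. If $G$ is semisimple without compact factors, then $T(\tau)\asymp\|d\tau\|$. The gap is then uniform over the whole principal series, outside any neighbourhood of the finitely many $\tau$ with $d\tau=0$.

\begin{rem}
Two questions are not settled here. Representations which come from a compact factor of $G$ have $T(\tau)=0$, and a uniform gap for them is the spectral gap problem for compact groups. Also, in the non-proximal case of Theorem \ref{thm:ren} we do not treat arbitrary norms.
\end{rem}

The proof is a form of Dolgopyat's method \cite{Do,Na}. Bounds of this kind are known for uniformly hyperbolic systems. See Sarkar--Winter \cite{SW} and Chow--Sarkar \cite{CS1} for twists by $M$ in rank one, \cite{CS2,DMS} for Anosov subgroups, and \cite{ARW1,BS,ARW2} for conformal iterated function systems with overlaps. From \cite{SW,CS1} we take the idea of producing $\fl$ from brackets of opposite directions and of bounding $d\tau$ from below by a Casimir operator. Large deviations for the visits to a cancellation set were used by Li--Pan \cite{LP} and Tsujii--Zhang \cite{TZ}. In our setting there is no Markov coding, no uniform contraction and no doubling property. In place of Dolgopyat's cones we use an explicit majorant and a distance adapted to $\tau$.

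\subsection*{Fourier decay}

Let $\nu$ be the $\mu$-stationary probability measure on $\PP$. Following Bourgain--Dyatlov \cite{BD}, Li proved Fourier decay of $\nu$ on split groups, for phases which are non-degenerate in the directions of the simple roots. For real hyperbolic spaces, decay is known for Patterson--Sullivan measures of convex cocompact groups \cite{LNP,BKS}. Theorem \ref{thm:good} extends Li's statement to every $G$. From it we deduce a van der Corput type estimate with no condition on directions, which is new for split groups as well.

\begin{thm}[Fourier decay]\label{thm:fou}
Let $G,\mu$ be as in Theorem \ref{thm:gap}. For every $q\ge1$ and $\gamma>0$ there are $p>q$ and $\epsilon>0$ with the following property. Let $r\in C^\gamma(\PP)$, and let $\varphi$ be a real $C^p$ function near $\supp r$ which has, at each point of $\supp r$, a nonzero derivative of order between $1$ and $q$. Then
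\[
\Big|\int e^{i\xi\varphi}r\,d\nu\Big|\le C\xi^{-\epsilon}\qquad(\xi\ge1).
\]
The constant $C$ is uniform on $C^p$-compact families of such $\varphi$.
\end{thm}

Even for $q=1$, the order $p$ has to depend on $\mu$ (Section \ref{sec:ex}).

\begin{cor}\label{cor:fou}
Let $\mu$ be strongly irreducible and proximal on $V$, with stationary measure $\nu_V$ on $\mathbb PV$. In any affine chart, and for any H\"older function $r$ with compact support in the chart, $\int e^{i\langle\zeta,x\rangle}r(x)\,d\nu_V(x)=O(\|\zeta\|^{-\epsilon})$ for some $\epsilon>0$.
\end{cor}

We go from the spectral gap to Fourier decay, as in \cite{Li18,ARW1,BS,ARW2}. In \cite{Li} the implication runs the other way.

\subsection*{Paper organization}

Section \ref{sec:pre} contains the Lie theory and the estimates on random walks that we need. Section \ref{sec:can} proves the central $L^2$ estimate. The theorems are deduced from it in Section \ref{sec:proof}, and Section \ref{sec:ex} gives the examples.

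\subsection*{Notation}

The constants $C,c>0$, and those in $\ll$, $\asymp$ and $O(\cdot)$, may change from line to line. They never depend on $\tau$, $\omega$, $n$ or the test function $f$. An event is \emph{exponentially small} if its probability is at most $Ce^{-cn}$. We write $c_\gamma(f)$ for the $\gamma$-H\"older constant of $f$.

\section{Random walks on reductive groups}\label{sec:pre}

\subsection{Reductive groups and representations}

For the structure theory see \cite[Ch.~6, 8]{BQ}. We realize $G$ as a matrix group stable under transposition $g\mapsto g^t$, with $K$ orthogonal and $A$ symmetric. Every algebraic representation is given a Euclidean norm compatible with transposition. We write $\|g\|$ for the norm of $\Ad g$, so that $\|g^{-1}\|=\|g\|$. The Cartan projection $\kappa$ satisfies $\|\kappa(hw)-\kappa(w)\|\le\|\kappa(h)\|$. The base point of $\PP$ is $\eta_o$.

We have $\fg=\fn^-\oplus\fl\oplus\fn$, with projections $p_{\fn^-},p_\fl,p_\fn$. The letter $\alpha$ always denotes a simple restricted root and $\beta$ a positive one. We write $\alpha\le\beta$ if $\alpha$ occurs in $\beta$. The component of $Y\in\fn^-$ in $\fg^{-\beta}$ is $Y_\beta$.

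\begin{lem}\label{lem:lie}
\begin{itemize}
\item[(i)] $\fg^{\pm\beta}$ is spanned by iterated brackets of vectors of the spaces $\fg^{\pm\alpha}$, $\alpha\le\beta$.
\item[(ii)] If $\dim\fg^{-\alpha}\ge2$, then $M$ is transitive on the unit sphere of $\fg^{-\alpha}$.
\item[(iii)] If $\fg$ is semisimple without compact ideals, then $\fl=\sum_\alpha\fl_\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
A nonzero $X\in\fg^\alpha$ belongs to an $\mathfrak{sl}_2$-triple whose middle element is the coroot $H_\alpha\in\fl_\alpha$. Hence $\fg^\beta=[X,\fg^{\beta-\alpha}]$ whenever $\beta(H_\alpha)>0$, where $\fg^0=\fl$. Induction on the height gives (i). For $\beta=\alpha$ we get $\fg^\alpha=[X,\fl]$. So the $M$-orbits on the sphere are open, which gives (ii) after transposition. By (i), $\fn^-\oplus\sum\fl_\alpha\oplus\fn$ is an ideal. It meets every noncompact simple ideal, which gives (iii).
\end{proof}

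For each $\alpha$ fix a proximal irreducible representation $V_\alpha$ whose highest weight $\chi_\alpha$ is, on $\fa\cap[\fg,\fg]$, a positive multiple of the fundamental weight of $\alpha$. Let $d_\alpha(\eta,\eta')$ be the sine of the angle between the images of $\eta$ and $\eta'$ in $\mathbb PV_\alpha$. Then $d=\max d_\alpha$ is equivalent to a Riemannian distance, and $d_\alpha(g\eta,g\eta')\le\|g\|^Cd_\alpha(\eta,\eta')$. Moreover
\begin{equation}\label{eq:chart}
d_\alpha(k\eta_o,ke^Y\eta_o)\asymp\sum_{\beta\ge\alpha}\|Y_\beta\|\qquad(k\in K,\ Y\in\fn^-,\ \|Y\|\le1).
\end{equation}
Indeed, write $\fn^-=\mathfrak u\oplus\mathfrak v$, where $\mathfrak u=\bigoplus_{\beta\ge\alpha}\fg^{-\beta}$ is an ideal and $\mathfrak v$ is the sum of the other root spaces. Then $e^Y=e^Ue^{Y_{\mathfrak v}}$ with $U\in\mathfrak u$ and $\|U\|\asymp\|Y_{\mathfrak u}\|$. The group $e^{\mathfrak v}$ fixes the highest weight line of $V_\alpha$, and the orbit map embeds $e^{\mathfrak u}$ in $\mathbb PV_\alpha$.

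\subsection{Holonomy}

Fix $\tau$ and put
\[
|Y|_\tau=\sum_\alpha T_\alpha\sum_{\beta\ge\alpha}\|Y_\beta\|,\qquad d_\tau=\sum_\alpha(1+T_\alpha)d_\alpha .
\]
By \eqref{eq:chart}, $d_\tau(k\eta_o,ke^Y\eta_o)\asymp\|Y\|+|Y|_\tau$ for $\|Y\|\le1$.

\begin{lem}\label{lem:cas}
For every $\alpha$ and $v\in E$ there are unit vectors $X\in\fg^\alpha$ and $Y\in\fg^{-\alpha}$ with $|d\tau([X,Y])v|\gg T_\alpha|v|$.
\end{lem}

\begin{proof}
Let $(Z_j)$ be an orthonormal basis of $\fl_\alpha$. As $L$ acts orthogonally on $\fl_\alpha$, the operator $-\sum d\tau(Z_j)^2$ is scalar by Schur's lemma. The scalar is at least $T_\alpha^2$. So $\sum|d\tau(Z_j)v|^2\ge T_\alpha^2|v|^2$, and each $Z_j$ is a fixed sum of brackets.
\end{proof}

\begin{lem}\label{lem:hol}
Let $u\in N$ and $Y\in\fn^-$, with $\|u\|\|Y\|$ less than a small constant. Then $ue^Y\in N^-\ell N$ for some $\ell\in L$, and
\begin{align*}
\|\tau(\ell)^{-1}-1\|&\ll\|u\|\,|Y|_\tau,\\
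\|\tau(\ell)^{-1}-1+d\tau(p_\fl\Ad(u)Y)\|&\ll\|u\|^2|Y|_\tau(\|Y\|+|Y|_\tau).
\end{align*}
\end{lem}

\begin{proof}
Let $\Phi$ be in the linear span of $\Ad N$. By Lemma \ref{lem:lie}(i), $\Phi$ is a combination of the identity and of products $\operatorname{ad}X_1\cdots\operatorname{ad}X_j$ with $X_i\in\fg^{\alpha_i}$ and $\alpha_i$ simple. Such a product contributes to $p_\fl\Phi Y_\beta$ only if $\sum\alpha_i=\beta$, and the contribution then lies in $\fl_{\alpha_1}$. Thus $p_\fl\Phi Y_\beta\in\sum_{\alpha\le\beta}\fl_\alpha$, and
\begin{equation}\label{eq:key}
\|d\tau(p_\fl\Phi Y)\|\ll\|\Phi\|\,|Y|_\tau .
\end{equation}
The decomposition $ue^{tY}=\bar u_t\ell_tu_t$ is obtained by solving
\[
\dot u_tu_t^{-1}=p_\fn\Ad(u_t)Y,\quad \ell_t^{-1}\dot\ell_t=Z_t:=p_\fl\Ad(u_t)Y,\quad \bar u_t^{-1}\dot{\bar u}_t=\Ad(\ell_t)p_{\fn^-}\Ad(u_t)Y .
\]
The first equation gives $\|\frac d{dt}\Ad u_t\|\ll\|u_t\|^2\|Y\|$. So the solution exists on $[0,1]$, with $\|u_t\|\le2\|u\|$ and $\|\Ad u_t-\Ad u\|\ll\|u\|^2\|Y\|$. By \eqref{eq:key},
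\[
\|d\tau(Z_t)\|\ll\|u\||Y|_\tau,\qquad\|d\tau(Z_t-Z_0)\|\ll\|u\|^2\|Y\||Y|_\tau .
\]
Both bounds follow by integrating $\frac d{dt}\tau(\ell_t)^{-1}=-d\tau(Z_t)\tau(\ell_t)^{-1}$, since $\tau$ is unitary.
\end{proof}

\subsection{Random walks and large deviation principles}

We use the following classical results, due mainly to Le Page and Guivarc'h. See \cite[Ch.~V]{BL} and \cite[Ch.~11, 13, 14]{BQ}, in particular Lemma 13.5 and Theorem 14.1 of \cite{BQ}.

\begin{prop}\label{prop:class}
Let $\mu$ be strongly irreducible on a Euclidean space $V$.
\begin{itemize}
\item[(i)] For each $\epsilon>0$, the events $|\log\|S_nv\|-n\lambda|>\epsilon n$ and $|\log\|S_n\|_V-n\lambda|>\epsilon n$ are exponentially small, uniformly in unit vectors $v$.
\end{itemize}
If $\mu$ is also proximal, it has a unique stationary probability $\nu_V$ on $\mathbb PV$, and for small $\gamma>0$:
\begin{itemize}
\item[(ii)] $\E\,d(S_nx,S_nx')^\gamma\le Ce^{-cn}d(x,x')^\gamma$ for all $x,x'\in\mathbb PV$.
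\item[(iii)] $\nu_V\{\R v:|\langle v,v'\rangle|\le\delta\|v\|\|v'\|\}\le C\delta^c$ for all $v'\ne0$ and $\delta>0$.
\item[(iv)] For $z$ near $0$, the operator $P_z$ on $C^\gamma(\mathbb PV)$ has a simple analytic eigenvalue $1+\lambda z+O(z^2)$. Its eigenprojection is analytic and equals $f\mapsto\int f\,d\nu_V$ at $0$. The rest of the spectrum stays in a disc of radius less than $1$.
\end{itemize}
\end{prop}

In the proximal case it follows that, for $v\ne0$,
\begin{equation}\label{eq:loss}
\Prob\big(\|S_nv\|\le\delta\|S_n\|_V\|v\|\big)\ll\delta^c+e^{-cn}.
\end{equation}
Indeed, let $(e_i)$ be an orthonormal basis. Apply (ii), with $x'$ distributed by the stationary measure, and (iii) to the transposed walk. Outside a set of the stated size, $|\langle v,S_n^te_i\rangle|\ge C\delta\|v\|\|S_n^te_i\|$ for all $i$.

Now let $\mu$ be Zariski dense in $G$. It is strongly irreducible and proximal in each proximal irreducible representation, and $\nu$ maps to $\nu_V$. There is $\sigma_\mu\in\fa$ with $\alpha(\sigma_\mu)>0$ for all $\alpha$ such that, for each $\epsilon>0$, the events $\|\kappa(S_n)-n\sigma_\mu\|>\epsilon n$ and $\|\sigma(S_n,k)-n\sigma_\mu\|>\epsilon n$ are exponentially small, uniformly in $k$ \cite[Thms.~10.9, 13.11, 13.17]{BQ}. Fix $\lambda_0,\lambda_1$ with $0<\lambda_0<\beta(\sigma_\mu)<\lambda_1$ for all $\beta$. Then, uniformly in $w\in G$,
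\begin{equation}\label{eq:ld}
\Prob\big(\exists\beta:\ \beta(\kappa(wS_n)-\kappa(w))\notin[\lambda_0n,\lambda_1n]\big)\ll e^{-cn}.
\end{equation}
To see this, note that $\kappa(wS_n)-\kappa(w)-\kappa(S_n)$ lies in $\fa\cap[\fg,\fg]$, where the $\chi_\alpha$ are coordinates. In $V=V_\alpha$ we have $\|w\|_V\|S_n^tv\|\le\|wS_n\|_V\le\|w\|_V\|S_n\|_V$ for a unit vector $v$ depending on $w$. Now apply \eqref{eq:loss} to the transposed walk.

For a polynomial $Q$ on $\fn^-$ with values in a Hilbert space, $\|Q\|$ denotes the largest norm of a coefficient, in a fixed basis of root vectors.

\begin{lem}[Non-concentration]\label{lem:nc}
For each $D$ there are $C,c>0$ such that the following holds for all such $Q$ of degree at most $D$ and all $0<\delta<1$.
\begin{itemize}
\item[(i)] Let $b\in G$. Outside a set of $\nu$-measure $C\|b\|^C\delta^c$, we have $b\eta=e^Y\eta_o$ with $\|Y\|\le1/\delta$ and $|Q(Y)|\ge\delta\|Q\|$.
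\item[(ii)] Let $k\in K$ and write $S_nk\in KAu$ with $u\in N$. Outside an event of probability $C(\delta^c+e^{-cn})$, we have $\|u\|\le1/\delta$ and $|Q(\log u^t)|\ge\delta\|Q\|$.
\end{itemize}
\end{lem}

\begin{proof}
Composing with a real linear form of norm $1$, we may assume that $Q$ is real and nonzero. The representation of highest weight $\sum\chi_\alpha$ embeds the algebraic flag variety in a projective space, and the open cell $N^-\eta_o$ is its intersection with an affine chart. So polynomials on $\fn^-$ are restrictions of polynomials on that chart. Passing to a multiple of the weight, we get a proximal irreducible representation $V$, with unit highest weight vector $v_0$, such that
\[
Q(Y)=\langle e^Yv_0,v_Q\rangle,\qquad\|v_Q\|\asymp\|Q\|,
\]
for all $Q$ of degree at most $\max(D,1)$. In particular $\|e^Yv_0\|\gg1+\|Y\|$. The complement of the open cell consists of the flags whose line in $V$ is orthogonal to $v_0$. Thus (i) follows from Proposition \ref{prop:class}(iii), applied to $b^tv_0$ and $b^tv_Q$.

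For (ii) put $g=S_nk$. The Iwasawa decomposition gives
\[
Q(\log u^t)=\langle gv_0,gv_Q\rangle/\|gv_0\|^2 .
\]
By Proposition \ref{prop:class}(ii), the lines of $gv_0$ and $gv_Q$ are close outside an exponentially small event. By \eqref{eq:loss}, the modulus of the right side then lies between $\delta\|v_Q\|/2$ and $\|v_Q\|/\delta$, outside an event of probability $C(\delta^c+e^{-cn})$. The upper bound, applied to the coordinate functions, gives $\|u\|\ll\delta^{-C}$. It remains to replace $\delta$ by a suitable power.
\end{proof}

\begin{lem}\label{lem:cover}
Let $(\mathcal F_j)$ be a filtration, and let $A_{j,q}\in\mathcal F_{j+q}$ satisfy $\Prob(A_{j,q}\mid\mathcal F_j)\le Ce^{-cq}$. Call $j$ bad if $A_{j,q}$ occurs for some $q\ge R$. If $R$ is large in terms of $C$ and $c$, the probability that $n$ given consecutive indices contain at least $n/100$ bad ones is at most $e^{-cn/400}$.
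\end{lem}

\begin{proof}
Starting from the left, cover the bad indices greedily by disjoint intervals $[j_i,j_i+q_i)$ such that $q_i\ge R$ and $A_{j_i,q_i}$ occurs. A given family of intervals arises with probability at most $\prod Ce^{-cq_i}$. Summing over the families with $\sum q_i\ge n/100$ gives at most $e^{-cn/200}\big(1+\sum_{q\ge R}Ce^{-cq/2}\big)^n$.
\end{proof}

\section{Cancellation}\label{sec:can}

Fix $\tau$ with $T=T(\tau)\ge t_0$, and a weight $\omega$. Extend $f\in C^\gamma(K,\pi)$ to $G$ by $f(x\ell u)=\tau(\ell)^{-1}f(x)$ for $\ell\in L$ and $u\in N$. Then $|f|$ is a function on $\PP$, and $P_{i\vartheta}f(x)=\int f(gx)\omega(g)\,d\mu(g)$. We write $f_m=P_{i\vartheta}^mf$, and $P$ for the Markov operator of $\mu$ on $\PP$.

If $\eta=k\eta_o$ and $\eta'=ke^Y\eta_o$, with $k\in K$ and $Y\in\fn^-$, put
\[
\Delta f(\eta,\eta')=|f(ke^Y)-f(k)|.
\]
This does not depend on the choice of $k$. For all other pairs put $\Delta f(\eta,\eta')=|f|(\eta)+|f|(\eta')$. In both cases
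\begin{equation}\label{eq:triv}
\big||f|(\eta)-|f|(\eta')\big|\le\Delta f(\eta,\eta')\le|f|(\eta)+|f|(\eta').
\end{equation}
Let $[f]=\sup\Delta f/d^\gamma$. The goal of this section is the following estimate.

\begin{prop}\label{prop:L2}
If $\|f\|_\infty+[f]\le1$ and $n\ge C\log(2+T)$, then $\int|f_n|^2d\nu\ll e^{-cn}$.
\end{prop}

\subsection{A majorant}

\begin{lem}\label{lem:step}
Let $f^g(x)=f(gx)$ and $e(g,\eta,\eta')=\min\{2,C\|g\|^Cd_\tau(\eta,\eta')\}$. Then
\[
\Delta f^g(\eta,\eta')\le\Delta f(g\eta,g\eta')+e(g,\eta,\eta')\,|f|(g\eta).
\]
\end{lem}

\begin{proof}
If $e=2$, use \eqref{eq:triv}. Otherwise $\eta=k\eta_o$ and $\eta'=ke^Y\eta_o$ with $\|Y\|+|Y|_\tau\ll d_\tau(\eta,\eta')$. Write $gk=k_1au$, so that $\|u\|\le\|g\|^2$. By Lemma \ref{lem:hol}, $ue^Y\in e^{Y'}\ell N$ with $Y'\in\fn^-$. Hence $gke^Y\in k_1e^{\Ad(a)Y'}a\ell N$. As $\tau$ is unitary and $a$ is central in $L$,
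\begin{equation}\label{eq:id}
|f(gke^Y)-\tau(\ell)^{-1}f(gk)|=\Delta f(g\eta,g\eta').
\end{equation}
The first bound of Lemma \ref{lem:hol} finishes the proof.
\end{proof}

For $\gamma$ small, Proposition \ref{prop:class}(ii) gives $\theta\in(0,1)$ such that
\begin{equation}\label{eq:contr}
\E\,d_\alpha(S_q\eta,S_q\eta')^\gamma\ll\theta^{3q}d_\alpha(\eta,\eta')^\gamma .
\end{equation}
Put $e_q=e(g_q,S_{q-1}\eta,S_{q-1}\eta')$. By \eqref{eq:contr} and the exponential moment,
\[
\E e_q^2\le2\E e_q\ll\theta^{3q}d_\tau(\eta,\eta')^\gamma .
\]
Iterating Lemma \ref{lem:step}, we get for $0\le p\le m$
\begin{equation}\label{eq:iter}
\E\,\Delta f_{m-p}(S_p\eta,S_p\eta')\le\E\,\Delta f(S_m\eta,S_m\eta')+\sum_{p<q\le m}\E\big[e_q\,|f_{m-q}|(S_q\eta)\big].
\end{equation}
The case $p=0$ yields the Lasota--Yorke inequality
\begin{equation}\label{eq:LY}
[f_m]\ll\theta^{3m}[f]+(1+T)^\gamma\|f\|_\infty .
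\end{equation}

From now on $\|f\|_\infty+[f]\le1$. Put $\phi_m=|f_m|^2$ for $m\ge0$, and $\phi_m=1$ for $m<0$. Then $\phi_m\le P\phi_{m-1}$ for all $m$. Our majorant is
\[
U_m=\sum_{q\ge0}\theta^qP^q\phi_{m-q}=\phi_m+\theta PU_{m-1}.
\]
It satisfies $\theta^{m+1}\le U_m\le PU_{m-1}$ for $m\ge0$, and $P^q\phi_{m-q}\le\theta^{-q}U_m$. Applying Cauchy--Schwarz to each term of the sum in \eqref{eq:iter}, we obtain
\begin{equation}\label{eq:smooth}
\E\,\Delta f_{m-p}(S_p\eta,S_p\eta')\ll\theta^p\,d_\tau(\eta,\eta')^{\gamma/2}\,U_m(\eta)^{1/2}.
\end{equation}

\subsection{The set without cancellation}

Let $p$ be a large integer, to be fixed later. Put $\epsilon_p=\theta^{3p}(1-\theta)/2$ and
\[
B_m=\{\eta\in\PP:\ U_m(\eta)>(1-\epsilon_p)PU_{m-1}(\eta)\}.
\]
On $B_m$ we have
\begin{equation}\label{eq:comp}
\phi_m=U_m-\theta PU_{m-1}\ge\tfrac{1-\theta}2PU_{m-1}\ge\tfrac{1-\theta}2U_m>0 .
\end{equation}
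The terms of $PU_{m-1}-U_m=\sum_q\theta^q(P^{q+1}\phi_{m-q-1}-P^q\phi_{m-q})$ are nonnegative, so this difference is at least $\theta^p(P^p\phi_{m-p}-\phi_m)$. Thus $P^p\phi_{m-p}-\phi_m\le\theta^{2p}\phi_m$ on $B_m$. Let $\Omega=\omega(g_1)\cdots\omega(g_p)$. The variable $\Omega f_{m-p}(S_px)$ has mean $f_m(x)$, so for $m\ge p$
\begin{equation}\label{eq:var}
\E\,|\Omega f_{m-p}(S_px)-f_m(x)|^2\le\theta^{2p}|f_m|^2(x\eta_o)\qquad(x\in K N^-,\ x\eta_o\in B_m).
\end{equation}

\begin{lem}\label{lem:rigid}
Let $m\ge p$, with $p$ large. Suppose that $\eta=k\eta_o$ and $\eta'=ke^Y\eta_o$ lie in $B_m$, and that $\|Y\|+|Y|_\tau$ is less than a small constant. Put $v=f_m(k)$. Then for every $\alpha$ and every unit vector $X\in\fg^\alpha$,
\[
|d\tau([X,Y_\alpha])v|\ll\big(\theta^p+|Y|_\tau(\|Y\|+|Y|_\tau)\big)|v| .
\]
The constants do not depend on $p$.
\end{lem}

\begin{proof}
Let $v'=f_m(ke^Y)$. By \eqref{eq:smooth} with $p=0$ and \eqref{eq:comp}, $|v'|\ll|v|$. Consider
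\[
Q(u)=v'-v+d\tau(p_\fl\Ad(u)Y)v,
\]
a polynomial of bounded degree in $\log u^t$. Write $S_pk\in KAu$. By Lemma \ref{lem:nc}(ii), with probability at least $3/4$ we have $\|u\|\ll1$ and $|Q(u)|\gg\|Q\|$. By \eqref{eq:var}, \eqref{eq:smooth}, \eqref{eq:comp} and Markov's inequality, with probability at least $3/4$ the three quantities
\[
|\Omega f_{m-p}(S_pk)-v|,\qquad|\Omega f_{m-p}(S_pke^Y)-v'|,\qquad\Delta f_{m-p}(S_p\eta,S_p\eta')
\]
are $O(\theta^p|v|)$. Take an outcome in both events. Identity \eqref{eq:id} gives $v'=\tau(\ell)^{-1}v+O(\theta^p|v|)$, where $ue^Y\in N^-\ell N$. By the second bound of Lemma \ref{lem:hol},
\[
\|Q\|\ll|Q(u)|\ll\big(\theta^p+|Y|_\tau(\|Y\|+|Y|_\tau)\big)|v| .
\]
Finally, the derivative of $t\mapsto Q(e^{tX})$ at $0$ is $d\tau([X,Y_\alpha])v$.
\end{proof}

For $w\in G$ put $s(w)=\max_\alpha T_\alpha e^{-\alpha\kappa(w)}$. Given $s_0,s_1>0$, we call $w$ \emph{admissible} if
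\[
s_0\le s(w)\le s_1\qquad\text{and}\qquad e^{-\alpha\kappa(w)}\le s_1\ \text{ for all }\alpha .
\]

\begin{prop}\label{prop:por}
There are $s_1,r>0$ such that for every $s_0>0$ there is $p$ with the following property. If $m\ge p$ and $w$ is admissible, then
\[
\nu\{z\in\PP:\ d(z,w^{-1}B_m)\le r\}\le1/100 .
\]
The numbers $s_1,r,p$ do not depend on $\tau,\omega,f$.
\end{prop}

\begin{proof}
Let $B=w^{-1}B_m$, and write $w=k_wal_w$ with $k_w,l_w\in K$ and $a=e^{\kappa(w)}$. By Lemma \ref{lem:nc}(i) there is $R_0$ such that $\{z:l_wz=e^Y\eta_o,\ \|Y\|\le R_0-1\}$ has measure at least $99/100$. If $r$ is small, we may therefore assume that some $z\in B$ satisfies $l_wz=e^{Y_0}\eta_o$ with $\|Y_0\|\le R_0$.

The element $ae^{Y_0}a^{-1}$ is bounded. Write it as $k'y$ with $k'\in K$ and $y\in AN$. Then $a^{-1}ya$ is bounded too, and
\[
w=kab,\qquad k=k_wk',\qquad b=(a^{-1}ya)e^{-Y_0}l_w,\qquad\|b\|\ll1,\qquad bz=\eta_o .
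\]
In particular $k\eta_o=wz\in B_m$, so $v=f_m(k)\ne0$. Choose $\alpha$ with $s(w)=T_\alpha e^{-\alpha\kappa(w)}$. By Lemma \ref{lem:cas} there are a unit vector $X\in\fg^\alpha$ and a real linear form $Q$ on $\fn^-$, with $\|Q\|=1$, such that
\[
|d\tau([X,Y'_\alpha])v|\gg T_\alpha|v|\,|Q(Y')|\qquad(Y'\in\fn^-).
\]
Let $\mathcal G_\delta=\{b^{-1}e^{Y'}\eta_o:\|Y'\|\le1/\delta,\ |Q(Y')|\ge\delta\}$. By Lemma \ref{lem:nc}(i) we can fix $\delta$, depending only on $G$ and $\mu$, such that $\nu(\mathcal G_\delta)\ge99/100$. We then fix $r$ so small that the $2r$-neighbourhood of $\mathcal G_\delta$ lies in $\mathcal G_{\delta/2}$, for all possible $b$ and $Q$. It suffices to show that $B$ does not meet $\mathcal G_{\delta/2}$.

Let $z'=b^{-1}e^{Y'}\eta_o\in B$ with $\|Y'\|\le2/\delta$. Then $wz'=ke^Y\eta_o\in B_m$, where $Y=\Ad(a)Y'$. Since $\kappa(w)$ is in the Weyl chamber, $\|Y\|\ll s_1/\delta$ and $|Y|_\tau\ll s(w)/\delta$. For $s_1$ small, Lemma \ref{lem:rigid} gives $s(w)|Q(Y')|\ll\theta^p+s(w)s_1/\delta^2$. Hence
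\[
|Q(Y')|\ll\theta^p/s_0+s_1/\delta^2 .
\]
This is less than $\delta/2$ if we choose first $s_1$ small and then $p$ large.
\end{proof}

\subsection{Counting the cancellations}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
Let $h_1,h_2,\dots$ be independent with law $\mu$. Put $\mathcal F_j=\sigma(h_1,\dots,h_j)$, $h_{m,j}=h_{m+1}\cdots h_j$ and $\xi_{j,q}=h_{j,j+q}\eta_o$. By \eqref{eq:contr},
\begin{equation}\label{eq:cauchy}
\Prob\big(d(\xi_{j,q},\xi_{j,q-1})>\theta^q\big)\ll\theta^{2q}.
\end{equation}
So $\xi_j=\lim_q\xi_{j,q}$ exists. It has law $\nu$, is independent of $\mathcal F_j$, and satisfies $\xi_{j-1}=h_j\xi_j$. By definition $U_m\le(1-\epsilon_p1_{B_m^c})PU_{m-1}$. Since $h_m$ is independent of $(\xi_j)_{j\ge m}$, descending induction gives
\[
\int\phi_n\,d\nu\le\E\,U_n(\xi_n)\le\frac1{1-\theta}\,\E\,(1-\epsilon_p)^{\#\{1\le m\le n:\ \xi_m\notin B_m\}} .
\]
It suffices to show that the exponent is at least $cn$ outside an exponentially small event. The constants are chosen in the order $s_1,r,R,H,s_0,p,R'$, starting from Proposition \ref{prop:por}. We assume $n\ge C\log(2+T)$, with $C$ large in terms of all of them. We say that a property holds for \emph{most} $j$ if, outside an exponentially small event, it fails for at most $n/100$ indices $j\in(n/2,n]$.

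\textbf{First step: matching scales.} Let $m(j)$ be the largest $m\in[0,j-R]$ with $s(h_{m,j})\le s_1$, or $0$ if there is none. Put $w_j=h_{m(j),j}$. Both are $\mathcal F_j$-measurable. Consider the conditions
\begin{itemize}
\item[(a)] $\lambda_0q\le\alpha\kappa(h_{j-q,j})\le\lambda_1q$ for all $\alpha$ and all $R\le q\le j$;
\item[(b)] $s(w_jh_{j,j+q})\le e^{-\lambda_0q}s(w_j)$ for all $q\ge R$.
\end{itemize}
By \eqref{eq:ld} and Lemma \ref{lem:cover}, each holds for most $j$ if $R$ is large. For (a) the lemma is applied to the reversed sequence $h_n,\dots,h_1$. We also require $e^{-\lambda_0R}\le s_1$. If $j>n/2$ satisfies (a), then $m=\lceil n/4\rceil$ is a candidate for $m(j)$. So $s(w_j)\le s_1$ and $m(j)\ge n/4\ge p$.

\textbf{Second step: multiplicities.} Fix $C_1$ such that $s(hw)\ge e^{-\lambda_0C_1\|\kappa(h)\|}s(w)$ for all $h,w$. Put $\psi(h)=R+1+C_1\|\kappa(h)\|$. Let $J_m$ be the set of $j\in(n/2,n]$ which satisfy (a), (b) and $m(j)=m$. If $j\in J_m$ and $m<j-R$, then $s(h_{m+1,j})>s_1$ by maximality, so
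\begin{equation}\label{eq:over}
s(w_j)>e^{-\lambda_0C_1\|\kappa(h_{m+1})\|}s_1 .
\end{equation}
Let $j<j'$ be in $J_m$, with $j'-j\ge R$. Then \eqref{eq:over} applies to $j'$, while (b) gives $s(w_{j'})\le e^{-\lambda_0(j'-j)}s_1$. Hence $j'-j\le C_1\|\kappa(h_{m+1})\|$. This proves
\[
\#J_m\le\psi(h_{m+1}).
\]
Choose $H$ with $\E[\psi(h_1)1_{\psi(h_1)>H}]<1/200$. By Cram\'er's inequality, $\sum_{m\le n}\psi(h_m)1_{\psi(h_m)>H}\le n/100$ outside an exponentially small event. So the following holds for most $j$:
\begin{itemize}
\item[(c)] if $j$ satisfies (a) and (b), then $\psi(h_{m(j)+1})\le H$.
\end{itemize}
If $j$ satisfies (a), (b) and (c), then $w_j$ is admissible with $s_0=\min(t_0e^{-\lambda_1R},s_1e^{-\lambda_0H})$. For the lower bound on $s(w_j)$, use (a) when $m(j)=j-R$, and \eqref{eq:over} otherwise. Let $p$ be given by Proposition \ref{prop:por} for this $s_0$.

\textbf{Third step: avoiding $B_m$.} By \eqref{eq:cauchy} and Lemma \ref{lem:cover}, we can choose $R'$ such that
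\begin{itemize}
\item[(d)] $d(\xi_{j,R'},\xi_j)\le r/2$
\end{itemize}
holds for most $j$, and fails for each given $j$ with probability at most $1/100$. Let $Z_j$ be the indicator of the event that $w_j$ is admissible, $m(j)\ge p$ and $d(\xi_{j,R'},w_j^{-1}B_{m(j)})\le r/2$. It is $\mathcal F_{j+R'}$-measurable, and $\E[Z_j\mid\mathcal F_j]\le2/100$ by Proposition \ref{prop:por}. Apply Azuma's inequality in each residue class modulo $R'$. It gives $\sum_{j\le n}Z_j\le3n/100$ outside an exponentially small event.

Thus, outside an exponentially small event, at least $n/4$ indices $j\in(n/2,n]$ satisfy (a)--(d) and $Z_j=0$. For each of them $\xi_j\notin w_j^{-1}B_{m(j)}$, that is, $\xi_{m(j)}\notin B_{m(j)}$. On these indices the map $j\mapsto m(j)$ is at most $H$ to one. So $\xi_m\notin B_m$ for at least $n/(4H)$ values of $m$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

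\subsection{Spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Put $\langle\tau\rangle=1+\|d\tau\|$, and let $\|f\|_\infty+[f]\le1$. By \eqref{eq:contr},
\[
\phi_{2n}\le P^n\phi_n\le\int\phi_n\,d\nu+C\theta^{3n}c_\gamma(\phi_n).
\]
Also $c_\gamma(\phi_n)\le2[f_n]\ll\langle\tau\rangle^\gamma$, by \eqref{eq:triv} and \eqref{eq:LY}. With Proposition \ref{prop:L2} this gives $\|f_{2n}\|_\infty\ll\langle\tau\rangle^Ce^{-cn}$ for all $n$. Applying \eqref{eq:LY} to $f_{2n}$ gives the same bound for $[f_{3n}]$.

Near the base point of $G/N$, both $(Y,\ell)\mapsto e^Y\ell N$ and $(k,a)\mapsto kaN$ are smooth coordinates, and $\|\tau(\ell)-1\|\ll(\langle\tau\rangle d(\ell,1))^\gamma$. Hence
\[
[f]+\langle\tau\rangle^\gamma\|f\|_\infty\asymp c_\gamma(f|_K)+\langle\tau\rangle^\gamma\|f\|_\infty .
\]
So the norm of $P_{i\vartheta}^n$ on $C^\gamma(K,\pi)$ is $O(\langle\tau\rangle^Ce^{-cn})$. By \eqref{eq:LY} it is also $O(\langle\tau\rangle^\gamma)$. A weighted geometric mean of these two bounds is $O(\langle\tau\rangle^{2\gamma}e^{-cn})$. This is the theorem for $\varpi=0$.

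Let $\varpi_0\in\fa^*$ be a unit vector, and consider the holomorphic family $\zeta\mapsto P^n_{i\vartheta+\zeta\varpi_0}$ on a small half-disc $\{|\zeta|\le a_1,\ \Re\zeta\ge0\}$. On the diameter its norm is $O(\langle\tau\rangle^{2\gamma}e^{-cn})$, by the case $\varpi=0$ with $t_0/2$ in place of $t_0$. On the arc its norm is $O(\langle\tau\rangle^\gamma C^n)$, by the exponential moment, because $k\mapsto g\cdot k$ and $k\mapsto\sigma(g,k)$ are $O(\|g\|^C)$-Lipschitz. The logarithm of the norm is subharmonic, and the harmonic measure of the arc seen from $\zeta=a$ tends to $0$ with $a$. The theorem follows for $\|\varpi\|\le a_0$.
\end{proof}

Now let $\mu$ be strongly irreducible on $V$, with unbounded image in $\mathrm{PGL}(V)$. Let $\mathcal H$ and $G$ be the groups of real points of the Zariski closure of $\Gamma_\mu$ and of its identity component. The group $G$ acts irreducibly, so it is reductive. Take a Euclidean norm for which $\mathcal H$ is stable under transposition. Then $\mathcal H=(\mathcal H\cap\mathrm O(V))G$.

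Let $V^\chi$ be the highest restricted weight space, which is the space of $N$-fixed vectors. Put $V_\eta=kV^\chi$ for $\eta=k\eta_o$. These spaces are permuted by $\mathcal H$, and
\[
\|gv\|=e^{\chi\sigma(g,k)}\|v\|\qquad(g\in G,\ v\in V_\eta).
\]
The measure is proximal if and only if $\dim V^\chi=1$. By unboundedness, $V^\chi\ne V$ and $\chi(H_\alpha)\ne0$ for some $\alpha$.

Let $t_1<t_2<\cdots$ be the times $n\ge1$ at which $S_n\in G$. Since $\mathcal H/G$ is finite, $t_1$ has an exponential tail. The law $\mu_G$ of $S_{t_1}$ is Zariski dense in $G$ and has an exponential moment, and every $\mu$-stationary measure is $\mu_G$-stationary \cite[Ch.~5]{BQ}.

\begin{proof}[Proof of Theorem \ref{thm:proj}]
For any norm on $V$, Proposition \ref{prop:class}(ii) gives, as for \eqref{eq:LY},
\begin{equation}\label{eq:LY2}
c_\gamma(P_{ib}^nf)\ll e^{-cn}c_\gamma(f)+|b|^\gamma\|f\|_\infty .
\end{equation}
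By the two interpolation arguments above, it is enough to prove $\|P^n_{ib}\|\ll(1+|b|)^Ce^{-cn}$ for $|b|\ge t_0$. A change of norm conjugates $P_{ib}$ by multiplication by $e^{ib\psi}$, with $\psi$ Lipschitz. So we may use the Euclidean norm just chosen.

Let $\|f\|_{C^\gamma}\le1$. Take $j=\lfloor\epsilon n\rfloor$, with $\epsilon$ so small that $\{t_j>n\}$ is exponentially small. For $x=V_\eta$, the strong Markov property gives
\[
P_{ib}^nf(x)=\sum_{q\le n}\int_0^1e^{-2\pi iqy}\,\E\Big[e^{2\pi iyt_j}e^{ib\sigma_V(S_{t_j},x)}(P_{ib}^{n-q}f)(S_{t_j}x)\Big]dy+O(e^{-cn}).
\]
The expectation is the $j$-th power of the operator of Theorem \ref{thm:gap}, applied to $\eta\mapsto P_{ib}^{n-q}f(V_\eta)$. Here the measure is $\mu_G$, the representation $\pi$ is trivial, $\vartheta=b\chi$, and $\omega(g)=\E[e^{2\pi iyt_1}\mid S_{t_1}=g]$. Since $T(\tau)\gg|b|$, we get $|P_{ib}^nf|\ll(1+|b|)^Ce^{-cn}$ on $\{V_\eta:\eta\in\PP\}$.

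This set is compact and invariant, so it carries $\nu_V$. By Proposition \ref{prop:class}(ii) and \eqref{eq:LY2}, the same bound holds for $|P^{2n}_{ib}f|\le P_0^n|P_{ib}^nf|$ on all of $\mathbb PV$. By \eqref{eq:LY2} again, it holds for $c_\gamma(P_{ib}^{3n}f)$.
\end{proof}

\subsection{Exponential error term}

\begin{proof}[Proof of Theorem \ref{thm:ren}]
\textbf{First step: vectors, in the proximal case.} We argue as in \cite{Li}. Let $x=\R v$ and $F(z)=(I-P_z)^{-1}1(x)$. A change of norm conjugates $P_z$ analytically, so Proposition \ref{prop:class}(iv) holds for every norm. Together with Theorem \ref{thm:proj}, it shows that $F$ is meromorphic on a strip $|\Re z|\le a$. Its only pole is at $0$, with residue $-1/\lambda$, and $F(z)\ll(1+|z|)^{2\gamma}$ away from $0$. On the line $\Re z=-a$ we have $F(z)=\sum_nP_z^n1(x)$, with dominated convergence, because $P_{-a}$ has spectral radius less than $1$.

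Let $f\in C^2$ be supported in $[-3,3]$. Then $\hat f(z)=\int e^{-zu}f(u)\,du\ll\|f\|_{C^2}(1+|z|)^{-2}$ on the strip. Moving the contour to $\Re z=a$, we get
\[
\sum_n\E f(\log\|S_nv\|-t)=\frac1{2\pi i}\int_{\Re z=-a}e^{-zt}\hat f(z)F(z)\,dz=\frac1\lambda\int f+O(e^{-at}\|f\|_{C^2}).
\]
Now approximate $1_{[0,h]}$ from above and from below at scale $e^{-at/3}$. This proves the estimate, also for $h\le2$.

\textbf{Second step: the general case.} If $\mu$ is proximal, let $\mathcal X=\mathbb PV$, $W=V$ and $d_0=1$. Otherwise let $\mathcal X=\{V_\eta\}$ and $d_0=\dim V^\chi$, and let $W$ be the span of the lines $\wedge^{d_0}V_\eta$. It is generated by a one-dimensional highest weight space, so $\mu$ is strongly irreducible and proximal on $W$. In both cases $g\in\mathcal H$ multiplies the norms of all vectors of a space $X\in\mathcal X$ by one factor $e^{\sigma(g,X)}$, and $d_0\sigma(g,X)=\sigma_W(g,\wedge^{d_0}X)$. By the first step, the renewal estimate holds for $\sigma(S_n,X)$, uniformly in $X$.

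Choose $X_1,\dots,X_q\in\mathcal X$ which span $V$. Then $\|g\|_V\ll\max_ie^{\sigma(g,X_i)}\le\|g\|_W^{1/d_0}$. Let $\iota$ be either the identity of $V$ or the map $\R\to V$, $1\mapsto v$. We must estimate the renewal sum of $\log\|S_n\iota\|$. Let $m=\lfloor\epsilon t\rfloor$ with $\epsilon$ small, and write $S_{m+n}=S_n'S_m$. Let $\Pi$ be the orthogonal projection onto $X=S_mX_1$, and put $y=\log\|\Pi S_m\iota\|$.

By Proposition \ref{prop:class}(ii) in $W$, there is $c_1>0$ such that all the $S_mX_i$ are $e^{-c_1m}$-close to $X$, outside an event of probability $O(e^{-cm})$. By Proposition \ref{prop:class}(i), outside such an event we therefore have
\[
\|(1-\Pi)S_m\|_V\ll e^{-c_1m}\|S_m\|_V,\qquad e^y\gg e^{-c_1m/4}\|S_m\|_V,\qquad0\le y\le t/2 .
\]
Fix such an $S_m$. For $n\ge m$, \eqref{eq:loss} in $W$ gives $e^{\sigma(S_n',X)}\gg e^{-c_1m/4}\|S_n'\|_V$ outside an event of probability $O(e^{-cm})$. Since $\|S_n'\Pi S_m\iota\|=e^{\sigma(S_n',X)+y}$, we then have
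\[
\log\|S_{m+n}\iota\|=\sigma(S_n',X)+y+O(e^{-c_1m/2}).
\]
In the renewal sums of both sides, the terms of total length at most $2m$ contribute $O(e^{-ct})$, by the exponential moment. So do the terms with $n>2t/\lambda$, by Proposition \ref{prop:class}(i). For the remaining $O(t)$ terms, the exceptional events contribute $O(te^{-cm})$. We conclude by the estimate for $\sigma(S'_n,X)$, applied to the interval $[t-y,t-y+h]$ enlarged or shrunk by $O(e^{-c_1m/2})$.
\end{proof}

\subsection{From spectral gap to Fourier decay}

For a $C^1$ function $\varphi$ on an open subset of $\PP$, let $\partial_\alpha\varphi(x)$ be the linear form $Y\mapsto\frac d{dt}\varphi(xe^{tY}\eta_o)|_{t=0}$ on $\fg^{-\alpha}$. Since $\alpha$ is simple,
\begin{equation}\label{eq:equiv}
\partial_\alpha\varphi(x\ell u)=\partial_\alpha\varphi(x)\circ\Ad\ell\qquad(x\in G,\ \ell\in L,\ u\in N).
\end{equation}
The next definition is adapted from \cite{Li}. For split groups, the conditions given there imply ours with a larger constant.

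\begin{defi}
A real $C^1$ function $\varphi$ on the $1/C_*$-neighbourhood $J$ of $\supp r$ is \emph{$(C_*,r)$ good} if there are $v_\alpha\ge0$, with $1/C_*\le\max v_\alpha\le C_*$, such that:
\begin{itemize}
\item[(G1)] $|\varphi(\eta)-\varphi(\eta')|\le C_*\sum_\alpha v_\alpha d_\alpha(\eta,\eta')$ for $\eta,\eta'\in J$ with $d(\eta,\eta')\le1/C_*$;
\item[(G2)] $v_\alpha/C_*\le\|\partial_\alpha\varphi(k)\|\le C_*v_\alpha$ for $k\in K$ with $k\eta_o\in\supp r$;
\item[(G3)] $\|\partial_\alpha\varphi(ke^Y)-\partial_\alpha\varphi(k)\|\le C_*v_\alpha\|Y\|$ for such $k$, and $\|Y\|\le1/C_*$ with $ke^Y\eta_o\in J$.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:good}
Let $G,\mu$ be as in Theorem \ref{thm:gap} and let $\gamma>0$. There are $\epsilon_0,\epsilon_1>0$ such that, for large $\xi$, if $\varphi$ is $(\xi^{\epsilon_0},r)$ good, $|r|\le1$ and $c_\gamma(r)\le\xi^{\epsilon_0}$, then $|\int e^{i\xi\varphi}r\,d\nu|\le\xi^{-\epsilon_1}$.
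\end{thm}

\begin{proof}
We may take $\gamma$ small. Dividing $\mathbf G$ by its centre and its anisotropic factors changes neither $\PP$ nor $\nu$. So we may assume that $\fg$ is semisimple without compact ideals. Then $T(\tau)\asymp\|d\tau\|$ by Lemma \ref{lem:lie}(iii).

We will choose small numbers $\epsilon_2$, then $\epsilon$, then $\epsilon_0$. Put $b_\alpha=e^{-2n\alpha(\sigma_\mu)}$, where $n$ is the least integer with $\max_\alpha\xi v_\alpha b_\alpha\le\Xi:=e^{\epsilon_2n}$. Then $n\asymp\log\xi$ and $\max_\alpha\xi v_\alpha b_\alpha\asymp\Xi$. Put $\delta=e^{-\epsilon n}$, and take $\epsilon_0$ with $\xi^{\epsilon_0}\le1/\delta$. Below, the exponents $C$ do not depend on $\epsilon_2,\epsilon,\epsilon_0$.

Let $g,h$ have law $\mu^{*n}$ and $z,z'$ have law $\nu$, all independent. By stationarity and Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\Big|\int e^{i\xi\varphi}r\,d\nu\Big|^2\le\E\Big[e^{i\xi(\varphi(hgz')-\varphi(hgz))}r(hgz')\overline{r(hgz)}\Big].
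\end{equation}

\textbf{First step: linearization.} Write $z=k_0\eta_o$, $gk_0=k_1a_1u_1$ and $hk_1=k_2a_2u_2$. By large deviations and Lemma \ref{lem:nc}, outside an exponentially small event we have
\[
\|\log a_i-n\sigma_\mu\|\le\epsilon n,\qquad\|u_i\|\le1/\delta,\qquad u_1k_0^{-1}z'=e^Y\eta_o,
\]
with $\|Y\|\le\delta^{-C}$ and $\|Y_\alpha\|\ge\delta^C$ for all $\alpha$. Put $a=a_1a_2$ and $\varsigma=e^{-\lambda_0n}$. Then $hgz=k_2\eta_o$ and $hgz'=k_2a(a_1^{-1}u_2a_1)e^Y\eta_o$.

The element $a_1^{-1}u_2a_1$ is $\varsigma\delta^{-C}$-close to the identity. So $hgz'=k_2ae^{Y'}\eta_o$ with $\|Y'-Y\|\le\varsigma\delta^{-C}$. Write $e^{Y'}=(\prod_\alpha e^{Y'_\alpha})e^Z$, in any fixed order. Then $Z$ has no component along simple roots, $\|Z\|\le\delta^{-C}$, and
\[
hgz'=k_2\Big(\prod_\alpha e^{\Ad(a)Y'_\alpha}\Big)e^{\Ad(a)Z}\eta_o .
\]
In particular $r(hgz')=r(hgz)+O(\varsigma^\gamma\delta^{-C})$.

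Suppose that $k_2\eta_o\in\supp r$. We integrate $\partial_\alpha\varphi$ along the factor of index $\alpha$, using (G2) and (G3). By \eqref{eq:chart}, the last factor moves the point by at most $b_\alpha\varsigma\delta^{-C}$ for each $d_\alpha$, and there we use (G1). The result is
\[
\xi(\varphi(hgz')-\varphi(hgz))=\xi\sum_\alpha\partial_\alpha\varphi(k_2)\Ad(a)Y_\alpha+O(\Xi\varsigma\delta^{-C}).
\]

Fix $g,z,z'$ as above. Let $\psi$ be a smooth cutoff on $\fa$, equal to $1$ on the unit ball. Define $F$ on $G/N$ by
\[
F(ka')=|r(k\eta_o)|^2\,\psi\Big(\frac{\log a'-n\sigma_\mu}{\epsilon n}\Big)\exp\Big(i\xi\sum_\alpha\partial_\alpha\varphi(k)\Ad(a_1a')Y_\alpha\Big).
\]
Up to $O(\Xi\varsigma^\gamma\delta^{-C})$ and an exponentially small term, the expectation over $h$ in \eqref{eq:CS} equals $\E F(hk_1)$.

\textbf{Second step: high frequencies.} Put $F_\tau(x)=\int_LF(x\ell)\tau(\ell)\,d\ell$. Then $F_\tau(x\ell u)=\tau(\ell)^{-1}F_\tau(x)$, so the columns of $F_\tau$ belong to $C^\gamma(K,\pi)$. With suitable normalizations and $\omega=1$, Fourier inversion on $L$ gives
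\[
\E F(hk_1)=\sum_\pi\dim\pi\int_{\fa^*}\operatorname{tr}(P_{i\vartheta}^nF_\tau)(k_1)\,d\vartheta .
\]
By \eqref{eq:equiv}, $F(k\ell)$ is smooth in $\ell$. By (G2) and (G3), its derivatives of order $2j$ in $\ell$ have $C^\gamma$ norm $O_j((\Xi/\delta)^{C(j+1)})$ as functions of $k$. Integrating by parts against the Laplacian of $L$, we get
\[
\|F_\tau\|_{C^\gamma}\ll_j(\Xi/\delta)^{C(j+1)}\langle\tau\rangle^{-2j}.
\]
The sum of $(\dim\pi)^2$ over $\|d\pi\|\le R$ grows polynomially in $R$. So, for a fixed large $j$, Theorem \ref{thm:gap} shows that the $\tau$ with $\|d\tau\|\ge1$ contribute $O((\Xi/\delta)^C\rho^n)$.

\textbf{Third step: low frequencies.} The other $\tau$ involve finitely many $\pi$ and bounded $\vartheta$. For them it is enough to bound $F_\tau(k)$, for $k\eta_o\in\supp r$. Choose $\alpha$ with $\xi v_\alpha b_\alpha\asymp\Xi$. For $\ell\in M$, let $\Theta(\ell)$ be the absolute value of the cosine of the angle between $\partial_\alpha\varphi(k)$ and $\Ad(\ell)Y_\alpha$.

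Use the simple roots as coordinates on $A$. The phase of $F(k\ell a')$ depends on $y=\alpha(\log a')$ only through one term, a multiple of $e^{-y}$. On the support of $F$ this term has size at least $\Xi\delta^C\Theta(\ell)$. One integration by parts in $y$ bounds the integral over $A$ by
\[
\delta^{-C}\min\big(1,(\Xi\Theta(\ell))^{-1}\big)\le\delta^{-C}(\Xi\Theta(\ell))^{-1/2}.
\]
By Lemma \ref{lem:lie}(ii), $\int_M\Theta^{-1/2}\ll1$. Hence $\|F_\tau\|_\infty\ll\delta^{-C}\Xi^{-1/2}$.

Altogether, \eqref{eq:CS} is at most an exponentially small term plus $O\big(\delta^{-C}(\Xi\varsigma^\gamma+\Xi^C\rho^n+\Xi^{-1/2})\big)$. Choosing $\epsilon_2$ and then $\epsilon$ small finishes the proof.
\end{proof}

\subsection{Phases of finite type}

\begin{lem}\label{lem:poly}
For each $D$ there are $C,c>0$ such that, for every $k\in K$ and every nonconstant real polynomial $Q$ on $\fn^-$ of degree at most $D$,
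\[
\Big|\int e^{iQ(Y)}\,d(k_*\nu)(e^Y\eta_o)\Big|\le C\|Q-Q(0)\|^{-c}.
\]
\end{lem}

\begin{proof}
Let $\xi=\|Q-Q(0)\|$, which we may assume large. View $\Phi=(Q-Q(0))/\xi$ as a function on $N^-$, and define $\varphi(k^{-1}\bar u\eta_o)=\Phi(\bar u)$. Let $\Phi_\beta$ be the left-invariant derivative of $\Phi$ along $\fg^{-\beta}$. It is a vector-valued polynomial of bounded degree. Put $v_\alpha=\|\Phi_\alpha\|$. By Lemma \ref{lem:lie}(i), each derivative along $\fg^{-\beta}$ is a combination of products of derivatives along the $\fg^{-\alpha}$ with $\alpha\le\beta$. Hence
\begin{equation}\label{eq:vb}
\|\Phi_\beta\|\ll\sum_{\alpha\le\beta}v_\alpha,\qquad\max_\alpha v_\alpha\asymp1 .
\end{equation}

Let $\delta=\xi^{-\epsilon}$. Take $r:\PP\to[0,1]$, with Lipschitz constant $\delta^{-C}$, which is equal to $1$ where $\|Y\|\le1/\delta$ and $\|\Phi_\alpha(e^Y)\|\ge\delta v_\alpha$ for all $\alpha$, and is supported where the same holds with $\delta/2$. By Lemma \ref{lem:nc}(i), $\int(1-r)\,d\nu\ll\delta^c$.

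We check that $\varphi$ is $(\delta^{-C},r)$ good. Let $\bar u=e^Y$ with $\|Y\|\le3/\delta$. For $\|Z\|\le1$ we have
\[
|\Phi(\bar ue^Z)-\Phi(\bar u)|\le\delta^{-C}\sum_\beta\|\Phi_\beta\|\|Z_\beta\| .
\]
The element $\bar u$ distorts each $d_\alpha$ by at most $\delta^{-C}$. So (G1) follows from \eqref{eq:vb} and \eqref{eq:chart}. Next, if $kx=\bar u\ell u$, then $\partial_\alpha\varphi(x)=\Phi_\alpha(\bar u)\circ\Ad\ell$ by \eqref{eq:equiv}. For $x$ within $\delta^C$ of the part of $K$ above $\supp r$, the elements $\bar u$ and $\ell$ have norms and Lipschitz constants at most $\delta^{-C}$. This gives (G2) and (G3). For $\epsilon$ small, Theorem \ref{thm:good} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fou}]
Take $p\ge8q\lambda_1/\lambda_0$ and $n=\lfloor\log\xi/(2q\lambda_1)\rfloor$. The integral is the expectation of $\int e^{i\xi\varphi(gz)}r(gz)\,d\nu(z)$, where $g$ has law $\mu^{*n}$. Write $g=kal$ with $k,l\in K$ and $a=e^{\kappa(g)}$. By \eqref{eq:ld} and Lemma \ref{lem:nc}(i), outside an exponentially small event we have $\lambda_0n\le\beta\kappa(g)\le\lambda_1n$ for all $\beta$, and $lz=e^Y\eta_o$ with $\|Y\|\le e^{\lambda_0n/2}$.

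Then $gz=ke^{\Ad(a)Y}\eta_o$, with $\|\Ad(a)Y\|\le e^{-\lambda_0n/2}$. So $r(gz)$ may be replaced by $r(k\eta_o)$, and only the $g$ with $k\eta_o\in\supp r$ matter. Let $Q_k$ be the Taylor polynomial of degree $p-1$ of $Y\mapsto\varphi(ke^Y\eta_o)$, and put $Q=\xi Q_k\circ\Ad a$. By the choice of $p$,
\[
\xi\varphi(gz)=Q(Y)+O(\xi e^{-p\lambda_0n/2})=Q(Y)+O(\xi^{-1}).
\]
By hypothesis and compactness, $Q_k$ has a coefficient of size $\gg1$ in some degree between $1$ and $q$. Therefore $\|Q-Q(0)\|\gg\xi e^{-q\lambda_1n}\ge\xi^{1/2}$, and Lemma \ref{lem:poly} concludes. All constants are uniform on compact families.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fou}]
The measure $\nu_V$ is the image under $\eta\mapsto V_\eta$ of the $\mu_G$-stationary measure on $\PP$. For a unit vector $\zeta$, the phase $\eta\mapsto\langle\zeta,V_\eta\rangle$ is real analytic over the chart. It is constant on no open set, since otherwise all the $V_\eta$ would lie in one hyperplane. By compactness, the order of its first nonzero derivative is bounded, uniformly in $\zeta$ and in $\eta$ above $\supp r$. Apply Theorem \ref{thm:fou}.
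\end{proof}

\section{Appendix: examples}\label{sec:ex}

\textbf{Unboundedness in Theorem \ref{thm:ren}.} Let $\mu$ be finitely supported on Euclidean similarities, with $\lambda>0$. Then $\log\|S_nv\|$ is an ordinary random walk, which takes polynomially many values up to time $n$. So the renewal measure has atoms of size $t^{-C}$ at arbitrarily large points $t$, and the estimate fails for $h=0$.

\medskip
\noindent\textbf{Proximality in Theorem \ref{thm:proj}.} Let $\mu$ be finitely supported in $\mathrm{SL}(V)$, strongly irreducible and not proximal, and take a good norm. Fix $n$ and $b$. By strong irreducibility, some line $x$ in some $V_\eta$ is an eigenline of no nonscalar $g^{-1}g'$ with $g,g'\in\supp\mu^{*n}$. For small $\epsilon$, let $f$ be the sum, over the distinct points $gx$, of the functions
\[
e^{-ib\sigma_V(g,x)}\max(0,\epsilon-d(\cdot,gx))^\gamma .
\]
Its $C^\gamma$ norm is at most $3$. Take $x'\subset V_\eta$ at distance $\epsilon$ from $x$. Each $g$ is a similarity on $V_\eta$, so $P_{ib}^nf(x')=0$, while $P^n_{ib}f(x)=\epsilon^\gamma$. Hence $P_{ib}$ has spectral radius at least $1$ for every $b$.

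\medskip
\noindent\textbf{Smoothness in Theorem \ref{thm:fou}.} Fix $p$ and let $G=\mathrm{SL}_2(\R)^2$. Let $\mu$ be uniform on two elements $(g_1,g_1')$ and $(g_2,g_2')$. Suppose that $g_1,g_2$ contract $[0,1]$ into disjoint subintervals, with derivatives at least $b>0$, and that $g_1',g_2'$ map $[0,1]$ into itself, with derivatives at most $b^{p+1}$. A generic such choice is Zariski dense. The support of $\nu$ is the graph of a function $\psi$ on a Cantor set, with $|\psi(x)-\psi(x')|\ll|x-x'|^{p+1}$. By Whitney's theorem, $\psi$ extends to a $C^p$ function. The phase $y-\psi(x)$ has no critical point, but it vanishes on $\supp\nu$.

\end{document}
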